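\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\CN}{{\cal C}}
\newcommand{\D}{{\cal D}}
\newcommand{\F}{{\cal F}}
\newcommand{\HH}{{\cal H}}
\newcommand{\K}{{\cal K}}
\newcommand{\M}{{\cal M}}
\newcommand{\SC}{{\cal S}}
\newcommand{\T}{{\cal T}}
\newcommand{\U}{{\cal U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\sl #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Rigidity of Sectors with Finite Dimension\\
and the Prevalence of Infinite Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A$ be a diffeomorphism covariant local net on $S^1$ and $\U$ the
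$U(1)$--current net. We show that $\A$ is the fixed point net of
$\U^{\otimes n}\otimes\B$ under a finite group, where $\B$ has only countably
many irreducible sectors with finite dimension. Every irreducible sector of
$\A$ with finite dimension comes from one of these and a charge in $\R^n$.
Thus, if $n=0$, all but countably many irreducible sectors have infinite
dimension. As a consequence we determine when infinite statistics occurs:
$\A$ has an irreducible sector with infinite dimension if and only if it is
not the tensor product of a completely rational net with finitely many copies
of $\U$.
\end{abstract}

\section{Introduction}

For many years superselection sectors with infinite statistics were regarded
as a pathology, and Buchholz and Fredenhagen \cite{BF} did rule them out for
massive particles. Chiral conformal field theory changed this picture.
Fredenhagen \cite{Fr} found irreducible sectors with infinite dimension for
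nets on the circle, and Rehren \cite{Re2} argued that the Virasoro algebra
should supply many more. Bertozzini, Conti and Longo \cite{BCL} then began a
general theory, motivated by the expectation that in low dimension infinite
statistics is the rule. Their paper deals with the positivity of the energy.
For diffeomorphism covariant nets, which we simply call conformal nets, that
problem was later settled by Weiner \cite{We}.

The expectation itself has mostly been tested on models. Carpi
\cite{Ca1,Ca2} confirmed it for the Virasoro net with $c=1$ and for a range of
sectors with $c>1$. The closest general results are due to Longo and Xu
\cite{LX}. They proved that the symmetrized square of a conformal net $\A$ has
an irreducible sector with infinite dimension unless $\A$ is completely
rational. They also proved a dichotomy: if all irreducible sectors of $\A$
have finite dimension, then either $\A$ is completely rational or there are
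uncountably many of them. This leaves two questions. Which nets realize the
second alternative? And, in an arbitrary net, how can sectors with finite
dimension form a continuum?

One way is familiar. The $U(1)$--current net $\U$ has a line of localized
automorphisms \cite{BMT}, and these give continuous families in tensor
products and in subnets of finite index. We shall show that there is no other
way. Every conformal net has the form
$$
\A=(\U^{\otimes n}\otimes\B)^\Gamma ,
$$
where $\Gamma$ is a finite group acting faithfully on the $n$ currents and
$\B$ has only countably many irreducible sectors with finite dimension. All
irreducible sectors of $\A$ with finite dimension are obtained from these, by
adding a charge and restricting (Theorem 5.3). No rationality or strong
additivity is assumed. If $n=0$, a condition that is often easy to check, then
in any family of inequivalent irreducible sectors all but countably many have
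infinite dimension.

As a consequence we complete the Longo--Xu dichotomy. The conformal nets
without infinite statistics are exactly the nets $\U^{\otimes n}\otimes\B$ with
$\B$ completely rational (Theorem 5.7). This agrees with the analogy with
locally compact groups proposed in \cite{BCL}: a connected locally compact
group has only finite--dimensional irreducible unitary representations exactly
when it is the product of $\R^n$ and a compact group, cf. \cite{Mo}.

The proof has two main steps. The first uses only the braiding. Once the
degenerate sectors have been removed by the Doplicher--Roberts construction, a
sector with finite dimension can be deformed, at fixed dimension, only by
multiplying it with automorphisms. The second step shows that an automorphism
with small lowest weight is generated by a current. Here we start, as in
\cite{BCL}, from Longo's identification \cite{Lo} of the dilations in a charged
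sector with a relative modular group. We deduce that the character of an
automorphism is dominated by the vacuum character, which is finite by a recent
theorem of Henriques and Tener \cite{HT2}. This leaves so little room on the
first excited level that the translation generator must act on the lowest
weight vector as a current does.

Our results are countability statements. We do not try to count the sectors
with infinite dimension, and we do not know whether $\B$ has only finitely many
irreducible sectors with finite dimension below any given energy.

\section{Braided tensor categories: a criterion for rigidity}

In this section $\T$ is a tensor C$^*$--category with irreducible unit
$\iota$, conjugates, subobjects, direct sums and a unitary braiding
$\varepsilon$, see \cite{LR,Mu2}. It may have uncountably many irreducible
objects. We write $d(\rho)$ for the dimension and, if $\rho$ is irreducible,
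$\kappa(\rho)$ for the statistics phase.

The monodromy is $M(\rho,\sigma)=\varepsilon(\sigma,\rho)
\varepsilon(\rho,\sigma)$. For irreducible $\rho,\sigma$ it acts on an
irreducible subobject $\nu\prec\rho\sigma$ as the scalar
$\kappa(\nu)\kappa(\rho)^{-1}\kappa(\sigma)^{-1}$. An object is {\it
degenerate} if its monodromy with every object is trivial. It is {\it bosonic}
if $\kappa=1$ on all its irreducible subobjects.

Let $s(\rho,\sigma)$ be the normalized standard trace of $M(\rho,\sigma)$. The
numbers $p(\nu|\rho)=\dim(\nu,\rho)\,d(\nu)/d(\rho)$ form a probability
distribution on the irreducible classes $\nu$. We shall use Rehren's
identities \cite{Re1}, which do not require rationality:
$$
s(\rho,\sigma)=s(\sigma,\rho)=\overline{s(\bar\rho,\sigma)}
=\sum_\nu p(\nu|\rho)\,s(\nu,\sigma), \eqno(2.1)
$$
$$
s(\rho_1\rho_2,\sigma)=s(\rho_1,\sigma)\,s(\rho_2,\sigma),\qquad
\sigma\ \mbox{irreducible}. \eqno(2.2)
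$$
We also put $\delta(\rho,\sigma)=\|M(\rho,\sigma)-1\|$. The operator
$M(\rho_1\rho_2,\sigma)$ is a product of unitary conjugates of
$M(\rho_1,\sigma)\times1$ and $1\times M(\rho_2,\sigma)$. Hence, by naturality,
$$
\delta(\nu,\sigma)\leq\delta(\rho_1,\sigma)+\delta(\rho_2,\sigma),\qquad
\nu\prec\rho_1\rho_2. \eqno(2.3)
$$

\stat{2.1 Lemma}{If $\nu,\sigma$ are irreducible, then
$\delta(\nu,\sigma)^2\leq 2d(\sigma)^2\,(1-\re s(\nu,\sigma))$.}

\pf If $\mu\prec\nu\sigma$ is irreducible, then $\nu\prec\mu\bar\sigma$, so
$d(\mu)\geq d(\nu)/d(\sigma)$. Thus every non--zero projection in
$(\nu\sigma,\nu\sigma)$ has normalized trace at least $d(\sigma)^{-2}$. The
positive element $(M-1)^*(M-1)$, with $M=M(\nu,\sigma)$, has trace
$2(1-\re s(\nu,\sigma))$, and the bound on its norm follows.
\eop

\stat{2.2 Lemma}{Let $\lambda$ be irreducible, $S$ a finite set of irreducible
objects and $0<\epsilon<1$. There is a finite set $S'$ of irreducible objects
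with the following property. If $\lambda'$ is irreducible and
$$
|s(\lambda',\sigma)-s(\lambda,\sigma)|<\tfrac12 d(\lambda)^{-2},\qquad
\sigma\in S', \eqno(2.4)
$$
then $\lambda'\bar\lambda$ has an irreducible subobject $\nu$ with
$\re s(\nu,\sigma)>1-\epsilon$ for all $\sigma\in S$.}

\pf We may assume $S\neq\emptyset$. Put
$w=\iota\oplus\bigoplus_{\sigma\in S}(\sigma\oplus\bar\sigma)$. By (2.1),
$s(\nu,w)$ is real, it is at least $-1+2/d(w)$, and
$$
1-s(\nu,w)=\frac{2}{d(w)}\sum_{\sigma\in S}d(\sigma)\,(1-\re s(\nu,\sigma)).
$$
So an irreducible $\nu$ that fails the required inequality satisfies
$|s(\nu,w)|\leq a$, where $a=1-2\epsilon/d(w)<1$. Choose $k$ with
$a^{2k}\leq\frac12d(\lambda)^{-2}$, and let $S'$ represent the irreducible
subobjects of $w^{2k}$.

Expanding in the first or in the second variable, (2.1) and (2.2) give
$$
s(\lambda'\bar\lambda,w^{2k})
=\sum_\nu p(\nu|\lambda'\bar\lambda)\,s(\nu,w)^{2k}
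=\sum_{\sigma\in S'}p(\sigma|w^{2k})\,s(\lambda',\sigma)\,
\overline{s(\lambda,\sigma)} .
$$
For $\lambda'=\lambda$ the first sum is at least its term $\nu=\iota$, which is
$d(\lambda)^{-2}$. The second sum then shows that
$s(\lambda'\bar\lambda,w^{2k})>\frac12d(\lambda)^{-2}\geq a^{2k}$ whenever (2.4)
holds. Going back to the first sum, we find $\nu\prec\lambda'\bar\lambda$ with
$|s(\nu,w)|>a$.
\eop

\stat{2.3 Proposition}{Assume that $\iota$ is the only irreducible degenerate
bosonic object of $\T$, up to equivalence. For every irreducible $\lambda$
there is a finite set $S'$ such that each irreducible $\lambda'$ satisfying
{\rm(2.4)} is equivalent to $\nu\lambda$, for some irreducible $\nu$.}

\pf Let $\tau\prec\lambda\bar\lambda$ be irreducible. If $\tau$ is degenerate,
then $\lambda\prec\tau\lambda$ and $M(\tau,\lambda)=1$ give $\kappa(\tau)=1$, so
$\tau\simeq\iota$. Hence for each of the finitely many other classes $\tau$
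there is an irreducible $\sigma_\tau$ with $\delta(\tau,\sigma_\tau)>0$. Let $S$
be the set of the $\sigma_\tau$.

By Lemma 2.1 and (2.1) there is $\epsilon>0$ such that, for irreducible $\nu$,
the inequality $\re s(\nu,\sigma_\tau)>1-\epsilon$ implies
$$
\delta(\bar\nu,\sigma_\tau)+\delta(\nu,\sigma_\tau)<\delta(\tau,\sigma_\tau).
$$
Take $S'$ and $\nu\prec\lambda'\bar\lambda$ from Lemma 2.2. By (2.3) none of
the above $\tau$ is contained in $\bar\nu\nu$. Therefore
$$
\dim(\nu\lambda,\nu\lambda)=\dim(\bar\nu\nu,\lambda\bar\lambda)=1 .
$$
Thus $\nu\lambda$ is irreducible, and it contains $\lambda'$ by Frobenius
reciprocity.
\eop

\stat{2.4 Corollary}{Let $\T$ be as in Proposition 2.3. Let $X$ be a set of
irreducible objects with a second countable topology such that
$s(\cdot,\sigma)$ is continuous on $X$ for every irreducible $\sigma$. Then $X$
contains only countably many objects up to equivalence and multiplication by
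objects of dimension one.}

\pf Fix a countable base. By Proposition 2.3 each $\lambda\in X$ has a basic
neighbourhood $O_\lambda$ whose elements have the form $\nu\lambda$, up to
equivalence. If $O_\lambda=O_{\lambda'}$, then $\lambda'\simeq\nu\lambda$ and
$\lambda\simeq\nu'\lambda'$. Hence $d(\nu)d(\nu')=1$, and $d(\nu)=1$.
\eop

\section{Preliminaries on conformal nets}

A {\it conformal net} is an isotone and local map $I\mapsto\A(I)$ from the open
non--dense intervals of $S^1$ to von Neumann algebras on a Hilbert space
$\HH$. It is covariant under a strongly continuous projective representation
$U$ of ${\rm Diff}^+(S^1)$, and $U(\gamma)$ commutes with $\A(I)$ if $\gamma$ is
the identity on $I$. On the M\"obius group, $U$ is a unitary representation
with conformal Hamiltonian $L_0\geq0$. Its invariant vectors are the multiples
of a cyclic unit vector $\Omega$, and $\omega=(\Omega,\cdot\,\Omega)$. We allow
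$\HH=\mathbb C$. A {\it gauge transformation} is a unitary that fixes $\Omega$,
normalizes every $\A(I)$ and commutes with $U$. Fixed point nets are understood
to act on their own vacuum subspace.

A {\it representation} $\pi$ is a family of normal unital representations
$\pi_I$ of the $\A(I)$ on a separable Hilbert space, compatible with
inclusions. A sector is an equivalence class of representations. The dimension
$d(\pi)$ is the square root of the index of
$\pi_I(\A(I))\subset\pi_{I'}(\A(I'))'$. We shall use the following known
results.

\begin{description}
\item{a)} The Reeh--Schlieder property, Haag duality and additivity hold, see
\cite{GL}. In particular $U(\gamma)\in\A(I)$ if $\gamma$ is supported in $I$.
The split property holds and $\HH$ is separable \cite{MTW}. If
$\HH\neq\mathbb C$, the $\A(I)$ are hyperfinite factors of type III.

\item{b)} $\Tr x^{L_0}<\infty$ for $0<x<1$ (\cite{HT2}, Theorem B).

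\item{c)} The finite energy vectors form, in a canonical way, a unitary vertex
operator algebra $V=\bigoplus_k V_k$. Its smeared fields generate $\A$ and its
Virasoro field generates $U$. If the conformal Hamiltonian of $\pi$ has
discrete spectrum with finite multiplicities, then the finite energy vectors
of $\pi$ form a unitary $V$--module, and $\pi$ maps the smeared fields to those
of the module (\cite{HT1}, Theorems A and C). Gauge transformations act as
automorphisms of $V$. Since $V_0=\mathbb C\Omega$, $V$ is simple \cite{CKLW}.

\item{d)} Every representation $\pi$ is covariant under a unitary
representation $U_\pi$ of the universal cover of the M\"obius group, with
values in the von Neumann algebra generated by $\pi$ \cite{DFK}. Up to a phase,
$U_\pi(g)$ is a product of operators $\pi_I(U(\gamma))$, according to a
factorization of $g$ into localized diffeomorphisms. The conformal Hamiltonian
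$L_\pi$ is positive (\cite{BCL} for finite dimension, \cite{We} in general). If
$\pi$ is factorial, the spectrum of $L_\pi$ lies in
$h(\pi)+\{0,1,2,\dots\}$, where $h(\pi)$ is the lowest weight. The vacuum is the
only irreducible sector with $h=0$.

\item{e)} Every representation is equivalent to a {\it morphism} $\rho$
localized in a given interval $I$, namely one with $\rho_{I'}={\rm id}$. Then
$\rho_K$ is an endomorphism of $\A(K)$ for $K\supset I$. The morphisms with
finite dimension form a category $\T(\A)$ as in Section 2, and
$\kappa(\rho)=e^{2\pi ih(\rho)}$ \cite{FRS,GL}. Those with dimension one are
called {\it automorphisms}.

\item{f)} Every representation is a direct integral of irreducible
representations (\cite{KLM}, Appendix C). If $\A$ is completely rational, all
its irreducible sectors have finite dimension \cite{KLM}. Conversely, if $\A$
has countably many irreducible sectors and all have finite dimension, then $\A$
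is completely rational \cite{LX}.
\end{description}

Given a finite--dimensional Euclidean space $E$, let
$\U_E\simeq\U^{\otimes\dim E}$ be the net generated on Fock space by currents
$J\in E$ with $[J_m,J'_n]=m(J,J')\delta_{m+n,0}$ and $J_0=0$. For each {\it
charge} $q\in E$ it has an automorphism $\gamma_q$, in which $J_0=(q,J)$ and
$h(\gamma_q)=\frac12\|q\|^2$. These multiply by adding the charges \cite{BMT}.

In a factorial representation of $\U_E$ the zero modes are scalars, and by d)
there is a lowest weight vector. So the representation is a multiple of some
$\gamma_q$. It follows that the irreducible representations of $\U_E\otimes\B$,
for any conformal net $\B$, are the $\gamma_q\otimes\mu$ with $\mu$ irreducible.
Clearly $d(\gamma_q\otimes\mu)=d(\mu)$.

Now fix intervals $I\Subset\tilde I$. Let $I_-,I_+$ be the two components of
$\tilde I\cap I'$ and put $M=\A(\tilde I)$. We give the set of morphisms
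localized in $I$ the weakest topology for which the maps
$\rho\mapsto f\circ\rho_{\tilde I}\in M_*$, $f\in M_*$, are norm continuous. It
is second countable, because $M_*$ is separable.

\stat{3.1 Lemma}{For $\sigma\in\T(\A)$, the function $s(\cdot,\sigma)$ is
continuous on the irreducible morphisms with finite dimension localized in
$I$.}

\pf Take $\sigma$ localized in $I$, and unitaries $u_\pm\in M$ such that
$\Ad u_\pm\circ\sigma$ is localized in $I_\pm$. Up to an adjoint, fixed by
conventions, $M(\sigma,\lambda)=u_-^*\lambda(u_-u_+^*)u_+$. The standard left
inverse $\phi_\sigma$ maps this operator to its normalized trace, since
$\lambda$ is irreducible. So $s(\lambda,\sigma)$, or its complex conjugate,
equals
$\omega\circ\phi_\sigma\big(u_-^*\lambda(u_-u_+^*)u_+\big)$. This has the form
$f(\lambda(x))$ with $f\in M_*$ and $x\in M$ fixed.
\eop

\stat{3.2 Lemma}{Let $\beta_k$ be irreducible morphisms localized in $I$ with
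$\beta_k(x)\to x$ weakly for all $x\in M$. Then $h(\beta_k)\to0$.}

\pf A M\"obius transformation $g$ near the identity is a product
$\gamma_1\gamma_2$ of diffeomorphisms supported in $\tilde I$ and in $I'$. By
d), $U_{\beta_k}(g)$ equals $\beta_k(U(\gamma_1))U(\gamma_2)$ up to a phase, so
$$
|(\Omega,U_{\beta_k}(g)\Omega)|\to|(\Omega,U(g)\Omega)|=1 .
$$
The elements $g$ with this property form a subgroup, so they exhaust the
universal cover. The phases cancel in commutators, and the group is perfect.
Hence $U_{\beta_k}(g)\Omega\to\Omega$ for every $g$. Taking for $g$ the rotations,
L\'evy's continuity theorem shows that the spectral measure of $L_{\beta_k}$ in
$\Omega$ converges weakly to the point mass at $0$.
\eop

\section{Rigidity in the case of automorphisms}

We treat automorphisms first. The general case will be reduced to this one by
means of Section 2.

The hermitian currents, namely the $J\in V_1$ with $J_n^*=J_{-n}$, form a real
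form of $V_1$. On every module they satisfy
$$
[J_m,J'_n]=(J_0J')_{m+n}+m(J,J')\,\delta_{m+n,0},\qquad
[L_m,J_n]=-nJ_{m+n}. \eqno(4.1)
$$
Let $E(\A)$ be the Euclidean space of the hermitian currents with $J_0=0$ on
$V$. It is preserved by all gauge transformations.

\stat{4.1 Lemma}{For every subspace $E\subset E(\A)$ there is a conformal net
$\A_1$ such that $\A=\U_E\otimes\A_1$.}

\pf The currents in $E$ obey the relations of $\U_E$, and $L_0$ is bounded
below. Hence $\HH=\HH_E\otimes\K$, where $\HH_E$ is the Fock space and $\K$ is
the space of vectors annihilated by their positive modes. By c), locality and
Haag duality for $\U_E$ we have
$$
\U_E(I)\otimes1\subset\A(I)\subset\U_E(I)\otimes B(\K).
$$
Since $\U_E(I)$ is a factor, the splitting theorem of Ge and Kadison \cite{GK}
gives $\A(I)=\U_E(I)\otimes\A_1(I)$. The Virasoro field of $V$ is the sum of the
Sugawara field of $E$ and a Virasoro field acting on $\K$. So $U$ factorizes as
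well, and $\A_1$ inherits the axioms from $\A$.
\eop

\stat{4.2 Proposition}{If $\alpha$ is an automorphism, then
$\Tr x^{L_\alpha}\leq\Tr x^{L_0}$ for $0<x<1$.}

\pf Let $\alpha$ be localized in $I$, and take $I\Subset K\Subset\tilde K$. Put
$N=\A(K)\subset M=\A(\tilde K)$, $\varphi_0=\omega$ and
$\varphi_1=\omega\circ\alpha^{-1}$. We use two facts.

First, by Longo's formula (\cite{Lo}, see also \cite{BCL}, Sect.~4) with
$d(\alpha)=1$, the suitably parametrized dilations of $K$ in $U_\alpha$ are the
unitaries $\Delta_K^{it}$. Here $\Delta_K$ is the relative modular operator of
$(\varphi_1,\varphi_0)$ on $N$. The same holds for $\tilde K$ and $M$.

Second, in any positive energy representation of the universal cover of the
M\"obius group, with conformal Hamiltonian $L$, the closure of
$\Delta_{\tilde K}^{1/4}\Delta_K^{-1/4}$ equals $e^{-\ell L}$ up to unitary
factors (\cite{BDL}, Prop.~3.1). The number $\ell$ depends only on the two
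intervals, and it takes every positive value as $\tilde K$ varies.

This closure maps $\Delta_K^{1/4}y\Omega$ to $\Delta_{\tilde K}^{1/4}y\Omega$
for $y\in N$. In the notation of the Appendix we therefore have
$$
t(\varphi_1,\varphi_0)=\Tr e^{-2\ell L_\alpha},\qquad
t(\varphi_0,\varphi_0)=\Tr e^{-2\ell L_0}.
$$
Moreover $t(\varphi_1,\varphi_1)=t(\varphi_0,\varphi_0)$, because $\alpha$ is an
automorphism of $M$ that maps $N$ onto itself. Now apply Proposition A.2.
\eop

From now on in this section $E=E(\A)$ and $\A=\U_E\otimes\A_1$. The second
paragraph from the end of the next proof is a variant of Li's argument on
vacuum--like vectors \cite{Li}.

\stat{4.3 Proposition}{There is $h_0>0$ such that every automorphism $\alpha$
with $h(\alpha)\leq h_0$ is equivalent to $\gamma_q\otimes\iota$ for some
$q\in E$.}

\pf Put $m=\dim V_1$. By b), $\Tr x^{L_0}=1+mx+O(x^2)$ as $x\to0$. So we may fix
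$0<x<(m+1)^{-1}$, and then $h_0>0$, such that
$$
\Tr x^{L_0}<x^{h_0}\,(1+(m+1)x).
$$
Let $h=h(\alpha)\leq h_0$, and let $m_k$ be the multiplicity of the eigenvalue
$h+k$ of $L_\alpha$. By Proposition 4.2 all $m_k$ are finite and
$m_0+m_1x<1+(m+1)x<2$. Hence
$$
m_0=1,\qquad m_1\leq m .
$$
By c), the finite energy vectors of $\alpha$ form a unitary $V$--module. Its
operator $L_0$ is $L_\alpha$, since a projective representation of the M\"obius
group has only one lift to the universal cover.

Let $\xi$ be a unit lowest weight vector. As $m_0=1$, there is a hermitian
current $Q$ such that $J_0\xi=(Q,J)\xi$ for all hermitian $J$. In particular
$(J_0J')_0\,\xi=[J_0,J'_0]\xi=0$. Then (4.1) gives, for hermitian $J,J'$,
$$
(J_{-1}\xi,J'_{-1}\xi)=(J,J'),\qquad (J_{-1}\xi,L_{-1}\xi)=(J,Q).
$$
By the first equation $J\mapsto J_{-1}\xi$ is an isometry of $V_1$ into the
eigenspace of $h+1$. It is onto, because $m_1\leq m$. The second equation now
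yields
$$
L_{-1}\xi=Q_{-1}\xi,\qquad \|Q\|^2=\|L_{-1}\xi\|^2=2h. \eqno(4.2)
$$

We claim that every eigenvalue $a$ of $Q_0$ on $V$ is an integer. Let $v$ be a
homogeneous eigenvector for $a$ of minimal weight. Since $Q_0$ commutes with
the $Q_n$, we have $Q_nv=0$ for $n>0$. The commutator formula then gives
$[Q_{-1},Y(v,z)]=az^{-1}Y(v,z)$ on the module, and by (4.2)
$$
(L_{-1}-Q_{-1})\,Y(v,z)\xi=\Big(\frac{d}{dz}-\frac az\Big)Y(v,z)\xi .
\eqno(4.3)
$$
The vectors whose fields annihilate $\xi$ form an ideal of $V$ (\cite{LL},
Sect.~4.5), and $V$ is simple. So the Laurent series $Y(v,z)\xi$ is not zero.
Let $z^j\zeta$ be its lowest term. The coefficients of $z^{j-1}$ in (4.3) give
$(j-a)\zeta=0$, which proves the claim.

Since $V_1$ is finite--dimensional, there is $k$, independent of $\alpha$, such
that a hermitian current belongs to $E$ as soon as its zero mode vanishes on
$W=V_0\oplus\dots\oplus V_k$. By (4.2), if we decrease $h_0$ once more, the
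self--adjoint operator $Q_0|_W$ has norm less than one. Its eigenvalues are
integers, so it vanishes, and $Q\in E$. Write $\alpha\simeq\gamma_q\otimes\beta$.
Then $(Q,J)=(q,J)$ for $J\in E$, so $Q=q$. Finally
$h=\frac12\|q\|^2+h(\beta)$, and (4.2) gives $h(\beta)=0$. Thus
$\beta\simeq\iota$.
\eop

\stat{4.4 Theorem}{Up to equivalence, the automorphisms of $\A=\U_E\otimes\A_1$
are the $\gamma_q\otimes\beta$, where $q\in E$ and $\beta$ runs through a
countable set.}

\pf Let $X$ be the space of the automorphisms localized in $I$. Partition $X$
according to the class of $\beta$. If $\alpha_k\to\alpha$ in $X$, then
$h(\alpha^{-1}\alpha_k)\to0$ by Lemma 3.2. By Proposition 4.3, $\alpha_k$
eventually lies in the same part as $\alpha$. So the parts are open. As $X$ is
second countable, there are countably many of them.
\eop

\section{The general case}

\subsection{Removing the degenerate sectors}

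Let $\A$ be a conformal net and $\T=\T(\A)$. Let $\SC\subset\T$ be the symmetric
subcategory of the degenerate bosonic objects. The construction of Doplicher
and Roberts \cite{DR}, in its version for the circle (\cite{Mu1}, see also
\cite{Ca2}), gives a local net $\F\supset\A$ and a compact group $G$ with
$\A=\F^G$. As a representation of $\A$, the Hilbert space of $\F$ is the sum of
the irreducible $\tau\in\SC$ with multiplicities $d(\tau)$. Each $\tau$ is
implemented by a multiplet of isometries in $\F$.

The $\tau$ have positive energy and integer spin. So $\F$ is a conformal net,
whose localized diffeomorphisms are implemented by the unitaries of $\A$, and
$G$ consists of gauge transformations. In particular the Hilbert space of $\F$
is separable, by a).

We recall how $\rho\in\T$, localized in $I$, extends to a morphism $\tilde\rho$
of $\F$, cf. \cite{Mu1,CDR}. Given an interval $K$, choose a unitary $u$ such
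that $\Ad u^*\circ\rho$ is localized in a short interval $J\subset K'$. Then
$u\in\A(L)$ for every interval $L\supset I\cup J$, so $u$ acts on the Hilbert
space of $\F$. The two ways of joining $I$ to $J$ give operators that differ by
the monodromies of $\rho$ with objects of $\SC$, and these are trivial. One sets
$\tilde\rho_K=\Ad u$ on $\F(K)$.

The morphism $\tilde\rho$ is localized in $I$ and commutes with $G$. The map
$\rho\mapsto\tilde\rho$ is a braided tensor $*$--functor, and $(\rho,\sigma)$ is
the $G$--invariant part of $(\tilde\rho,\tilde\sigma)$. If $\rho\in\SC$, then
$\tilde\rho$ is a multiple of the identity. The conjugate equations are
preserved, so $\tilde\rho$ has finite dimension. Let $\D\subset\T(\F)$ be the
full subcategory of the subobjects of the $\tilde\rho$. This is M\"uger's modular
closure \cite{Mu2}, except that degenerate fermions are not removed.

\stat{5.1 Lemma}{Let $\rho\in\T$ be irreducible.
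\begin{description}
\item{\rm i)} $G$ permutes transitively the classes of the irreducible
subobjects of $\tilde\rho$.
\item{\rm ii)} $\rho$ is contained in the restriction to $\A$ of each of them.
\item{\rm iii)} $\iota$ is the only irreducible degenerate bosonic object of
$\D$.
\end{description}}

\pf The algebra $(\tilde\rho,\tilde\rho)$ is finite--dimensional and its
$G$--invariant part is $\mathbb C$. This gives i).

The restriction of $\tilde\rho$ to $\A$ contains $\rho$, acting on the
$G$--invariant vectors. Morphisms conjugate under $G$ have equivalent
restrictions to $\A$, so ii) follows from i).

Let $\tau\prec\tilde\rho$ be irreducible, degenerate in $\D$ and bosonic. Its
$G$--conjugates are degenerate too. Hence $\tilde\rho$ is degenerate by i), and
so is $\rho$. By ii), $h(\rho)-h(\tau)$ is an integer, so $\rho$ is bosonic by
e). Thus $\rho\in\SC$ and $\tau\simeq\iota$.
\eop

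If $N\subset G$ is a closed normal subgroup, then $\tilde\rho$ restricts, on the
$N$--invariant vectors, to a morphism of $\F^N$ with finite dimension. We call it
the extension of $\rho$ to $\F^N$. Statements i) and ii) hold for it, with the
same proof.

We also need the following form of Clifford's theorem.

\stat{5.2 Lemma}{Let $\Gamma$ be a finite group of gauge transformations of a
conformal net $\CN$. Let $\lambda,\lambda'$ be irreducible representations of
$\CN$ whose restrictions to $\CN^\Gamma$ are not disjoint. Then
$\lambda'\simeq\lambda\circ g$ for some $g\in\Gamma$.}

\pf Let $\cal E$ be the average over $\Gamma$. Choose a finite Pimsner--Popa
basis $v_a\in\CN(I)$, so that $x=\sum_av_a{\cal E}(v_a^*x)$ for $x\in\CN(I)$. By
the Reeh--Schlieder property this means that $\sum_av_aev_a^*=1$, where $e$ is
the projection onto the $\Gamma$--invariant vectors. Hence the $v_a$ are also a
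basis for $\CN(K)$ whenever $K\supset I$.

Let $t\neq0$ intertwine the two restrictions, and put
$$
t_g=\sum_a\lambda'(v_a)\,t\,\lambda(g(v_a^*)),\qquad g\in\Gamma .
$$
Expanding $xv_a$ in the basis shows that
$\lambda'(x)t_g=t_g\lambda(g(x))$ for $x\in\CN(I)$. The same expansion shows that
$t_g$ does not depend on the basis. So $t_g$ does not change when $I$ is
enlarged, and it is therefore independent of $I$. Thus $t_g$ intertwines
$\lambda\circ g$ and $\lambda'$. Since $\sum_gt_g=|\Gamma|\,t$, some $t_g$ is not
zero.
\eop

\subsection{Sectors with finite dimension}

\stat{5.3 Theorem}{Let $\A$ be a conformal net. There are an integer $n\geq0$,
a conformal net $\B$ and a finite group $\Gamma$ of gauge transformations of
$\U^{\otimes n}\otimes\B$, acting faithfully on the space $\R^n$ of the currents
of the first factor, with the following properties.
\begin{description}
\item{\rm i)} $\A=(\U^{\otimes n}\otimes\B)^\Gamma$.
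\item{\rm ii)} The irreducible sectors of $\A$ with finite dimension are exactly
the irreducible components of the restrictions of the $\gamma_q\otimes\mu$. Here
$q\in\R^n$ and $\mu$ is an irreducible sector of $\B$ with finite dimension.
\item{\rm iii)} $\B$ has only countably many irreducible sectors with finite
dimension.
\end{description}}

\pf Let $\F$, $G$ and $\D$ be as above. Put $E=E(\F)$ and write
$\F=\U_E\otimes\F_0$. The group $G$ acts orthogonally on $E$. The vectors with
finite orbit form an invariant subspace $E_1\subset E$. Let $n=\dim E_1$ and let
$N$ be the kernel of the action on $E_1$. Then $\Gamma=G/N$ is finite, because
$N$ is the stabilizer of a basis of $E_1$.

By Lemma 4.1, $\F=\U_{E_1}\otimes\F_1$. The elements of $N$ commute with the
first factor, so they act on $\F_1$ alone. Therefore
$$
\CN:=\F^N=\U_{E_1}\otimes\B,\qquad \B=\F_1^N,\qquad \A=\CN^\Gamma ,
$$
and i) holds.

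Let $\rho\in\T$ be irreducible. Its extension to $\CN$ has finite dimension, and
$\rho$ is contained in the restriction of any irreducible component of this
extension. Such a component has the form $\gamma_q\otimes\mu$ with
$d(\mu)<\infty$. Conversely, restriction to a subnet of finite index preserves
finiteness of the dimension. This proves ii).

To prove iii) we first describe $\D$. By Lemma 5.1 iii) and Lemma 3.1, Corollary
2.4 applies to the irreducible objects of $\D$ localized in $I$. So they are
countable in number, up to equivalence and multiplication by automorphisms of
$\F$. By Theorem 4.4 there is then a countable set $\Lambda$ of sectors of
$\F_0$ such that every irreducible object of $\D$ is equivalent to
$$
\gamma_p\otimes\mu',\qquad p\in E,\quad \mu'\in\Lambda . \eqno(5.1)
$$
Its class has a finite $G$--orbit by Lemma 5.1 i), so in fact $p\in E_1$.

Now let $\mu$ be an irreducible sector of $\B$ with finite dimension. Choose an
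irreducible component $\rho$ of the restriction of $\iota\otimes\mu$ to $\A$, and
an irreducible component $\lambda$ of the extension of $\rho$ to $\CN$. The
restrictions of $\lambda$ and of $\iota\otimes\mu$ both contain $\rho$. By Lemma
5.2 these two sectors are conjugate under $\Gamma$. Hence $\lambda$ has charge
zero.

It follows that the restriction of $\tilde\rho$ to $\U_{E_1}$ contains the vacuum
representation. So $\tilde\rho$ has a component (5.1) with $p=0$. By Lemma 5.1
ii), $\rho$ is contained in the restriction to $\A$ of $\iota\otimes\mu'$ for some
$\mu'\in\Lambda$. A representation on a separable space has countably many
inequivalent irreducible subrepresentations. Hence $\rho$ belongs to a countable
set of sectors that does not depend on $\mu$. By Lemma 5.2 again, each $\rho$
arises from at most $|\Gamma|$ sectors $\mu$, and iii) follows.
\eop

\stat{5.4 Corollary}{A conformal net has uncountably many irreducible sectors
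with finite dimension if and only if it is a conformal subnet of finite index
in a net of the form $\U\otimes\B'$.}

\pf If there are uncountably many such sectors, then $n\geq1$ in Theorem 5.3.
Conversely, the restrictions of the $\gamma_q\otimes\iota$, $q\in\R$, have finite
dimension. Their lowest weights $q^2/2$ take uncountably many values.
\eop

\subsection{Construction of a sector with infinite dimension}

We now show that the group $\Gamma$, if it is not trivial, forces infinite
statistics. The next lemma is a form of the known fact that representations of
a conformal net are determined by local data, cf. \cite{He}.

\stat{5.5 Lemma}{Let $0<r<\pi$. Suppose that we are given normal representations
$\pi_J$ of $\A(J)$ on a common separable Hilbert space, for all intervals $J$ of
length less than $r$. Assume that they are compatible with inclusions, and that
their ranges commute for disjoint intervals. Then they extend to a
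representation of $\A$.}

\pf Let $K$ be an interval. Choose a diffeomorphism
$\gamma=\gamma_m\cdots\gamma_1$ such that $\gamma K$ has length less than $r$, and
each $\gamma_j$ is supported in an interval $J_j$ of length less than $r/3$. Let
$w_j\in\A(J_j)$ be a unitary representing $U(\gamma_j)$, and put
$v_j=\pi_{J_j}(w_j)$. Define
$$
\pi_K=\Ad(v_m\cdots v_1)^*\circ\pi_{\gamma K}\circ\Ad(w_m\cdots w_1).
$$
If $J$ has length less than $r/3$, then
$\Ad v_j\circ\pi_J=\pi_{\gamma_jJ}\circ\Ad w_j$. Indeed, either $J\cup J_j$ is an
interval of length less than $r$, or $J$ and $J_j$ are disjoint and both sides
equal $\pi_J$.

Every point of $K$ has a neighbourhood $J\subset K$ whose successive images under
the $\gamma_j$ all have length less than $r/3$. On $\A(J)$ we then have
$\pi_K=\pi_J$. By additivity and normality, the $\pi_K$ are compatible with
inclusions and extend the given family.
\eop

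\stat{5.6 Proposition}{If $\Gamma$ is not trivial in Theorem 5.3, then $\A$ has
an irreducible sector with infinite dimension.}

\pf We keep the notation $\A=\CN^\Gamma$ of the proof of Theorem 5.3, and we let
$\HH$ be the Hilbert space of $\CN$. Fix $I\Subset\tilde I$ and $I_\pm$ as in
Section 3. For $x\in\CN(I_-)$ and $y\in\CN(I_+)$ put
$$
u=\sum_{k\in\Gamma}k(x)\,k(y)\in\A(\tilde I)\cap\A(I').
$$
Every representation $\lambda$ of $\CN$ satisfies
$\lambda_{\tilde I}(u)=\lambda_{I'}(u)$, as one sees term by term. By Theorem 5.3
ii), the same is true for every irreducible representation of $\A$ with finite
dimension. In view of f), it is enough to find a representation $\pi$ of $\A$
and elements $x,y$ such that $\pi_{\tilde I}(u)\neq\pi_{I'}(u)$.

We use the soliton of Longo and Xu \cite{LX}. Put $\M=\CN\otimes\CN$. On an
interval $K$ the square root has two branches, whose images have disjoint
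closures. By diffeomorphism covariance and the split property, each ordering of
the branches defines a normal representation $\Phi_K$ of $\M(K)$ on $\HH$. Order
the branches on $I'$ and on $\tilde I$ so that they agree on $I_-$. The orderings
are then opposite on $I_+$.

Since $\M(I')$ is a factor of type III, there is a unitary
$W:\HH\to\HH\otimes\HH$ with $\Ad W\circ\Phi_{I'}={\rm id}$. Put
$\theta=\Ad W\circ\Phi_{\tilde I}$. This is the identity on $\M(I_-)$ and the flip
on $\M(I_+)$. If $I\subset K\subset\tilde I$, then $\theta(\M(K))$ commutes with
$\M(K')$, so $\theta(\M(K))\subset\M(K)$ by Haag duality.

Fix $g\in\Gamma$, $g\neq1$, and consider the endomorphism
$$
\eta=\theta\circ(g\otimes1)\circ\theta\circ(g^{-1}\otimes1)
$$
of $\M(\tilde I)$. It maps each of the above $\M(K)$ into itself. It is the
identity on $\M(I_-)$, and it equals $g^{-1}\otimes g$ on $\M(I_+)$. Define
$$
\pi_{\tilde I}(a)=\eta(1\otimes a),\quad a\in\A(\tilde I),\qquad\qquad
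\pi_{I'}(a)=1\otimes a,\quad a\in\A(I').
$$
These two maps agree on $\A(I_\pm)$, because $g$ fixes $\A$.

Let $r$ be less than half the lengths of $I_\pm$, and let $K\supset I$ be the
interval whose endpoints are the midpoints of $I_\pm$. We obtain compatible
representations $\pi_J$ for all intervals of length less than $r$. Take two
disjoint such intervals. If both lie in $\tilde I$, or both lie in $I'$, the
ranges commute. Otherwise one lies in $K$ and the other in $K'$, and the ranges
lie in $\M(K)$ and $\M(K')$. So Lemma 5.5 gives a representation $\pi$. By
additivity it has the above values on $\tilde I$ and on $I'$. Thus
$$
\pi_{I'}(u)=1\otimes\sum_kk(x)\,k(y),\qquad
\pi_{\tilde I}(u)=1\otimes\sum_kk(x)\,gk(y).
$$
Suppose that these are equal for all $x,y$. Taking vacuum expectation values,
we get
$$
(x^*\Omega,y\Omega)=\Big(x^*\Omega,\ \frac1{|\Gamma|}\sum_kk^{-1}gk\,y\Omega\Big).
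$$
By the Reeh--Schlieder property, the average of the unitaries $k^{-1}gk$ is the
identity. This forces $g=1$, a contradiction.
\eop

\stat{5.7 Theorem}{For a conformal net $\A$ the following are equivalent:
\begin{description}
\item{\rm a)} every irreducible sector of $\A$ has finite dimension;
\item{\rm b)} $\A\simeq\U^{\otimes n}\otimes\B$, with $n\geq0$ and $\B$ completely
rational.
\end{description}}

\pf b) $\Rightarrow$ a). The irreducible sectors are the $\gamma_q\otimes\mu$, and
$d(\mu)<\infty$ by fact f) of Section 3.

a) $\Rightarrow$ b). By Proposition 5.6 the group $\Gamma$ is trivial, so
$\A=\U^{\otimes n}\otimes\B$. If $\mu$ is an irreducible sector of $\B$, then
$d(\mu)=d(\iota\otimes\mu)<\infty$. By Theorem 5.3 iii) there are countably many
such $\mu$. Hence $\B$ is completely rational, by the theorem of Longo and Xu
recalled in f).
\eop

\subsection{Examples}

In many models the integer $n$ can be determined by looking at the fields of
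weight two.

\stat{5.8 Corollary}{Let $\A$ be a conformal net with central charge $c$ and
$\dim V_2=1$.
\begin{description}
\item{\rm i)} Either $c$ is an integer and $\A$ is the fixed point net of
$\U^{\otimes c}$ under a finite group, or $\A$ has only countably many
irreducible sectors with finite dimension.
\item{\rm ii)} Either $\A$ is completely rational, or it has an irreducible
sector with infinite dimension.
\end{description}}

\pf Suppose that $n\geq1$ in Theorem 5.3. The Sugawara vector of
$\U^{\otimes n}$ is $\Gamma$--invariant, so it lies in $V_2$. The conformal vector
of $\B$ lies in $V_2$ as well and is orthogonal to it, so it vanishes. Hence $\B$
is trivial and $c=n$, which proves i). The weight two subspace of $\U$ has
dimension two, so ii) follows from Theorem 5.7.
\eop

For instance, the first statement applies to the Virasoro nets and to the
$W_3$ nets of \cite{CTW}. When $c$ is not an integer, all but countably many of
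their irreducible sectors have infinite dimension.

The group $\Gamma$ cannot be omitted from Theorem 5.3. The even subnet of $\U$
contains no current, but the restrictions of the $\gamma_q$ give it a continuum
of sectors with dimension two. Nor can diffeomorphism covariance be weakened to
M\"obius covariance. The net generated by the derivative of the current has a
continuum of inequivalent automorphisms (\cite{BCL}, Sect.~5.3), and it contains
no Virasoro field.

\appendix
\section{Appendix. A trace inequality for relative modular operators}

Let $\varphi,\psi$ be faithful normal states on a von Neumann algebra $M$, and
let $\xi_\psi$ be the GNS vector of $\psi$. The relative modular operator
$\Delta_{\varphi,\psi}$ is associated with the closure of the quadratic form
$x\xi_\psi\mapsto\varphi(xx^*)$. We consider the positive definite quadratic form
$$
Q^M(x)=Q^M_{\varphi,\psi}(x)=\|\Delta_{\varphi,\psi}^{1/4}\,x\xi_\psi\|^2,
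\qquad x\in M .
$$
For a unital subalgebra $N\subset M$ we define $Q^N$ in the same way, using the
restricted states. The following lemma is well known, cf. \cite{Ko}.

\stat{A.1 Lemma}{We have $Q^M\leq Q^N$ on $N$. If $N$ is generated by an
increasing sequence of subalgebras $P_k$, then $Q^{P_k}(x)\to Q^N(x)$ for
$x\in\bigcup_kP_k$, and $\bigcup_kP_k$ is dense in $N$ for $Q^N$.}

\pf For $a\geq0$ we have
$a^{1/2}=\pi^{-1}\int_0^\infty a(a+s)^{-1}s^{-1/2}\,ds$, and $a(a+s)^{-1}$ is the
minimum over $y\in\mathbb C$ of $|1-y|^2+s^{-1}a|y|^2$. Since $M\xi_\psi$ is a form
core, the spectral theorem gives
$$
Q^M(x)=\frac1\pi\int_0^\infty\ \inf_{y\in M}
\Big\{\psi\big((x-y)^*(x-y)\big)+s^{-1}\varphi(yy^*)\Big\}\,\frac{ds}{s^{1/2}} .
$$
The first assertion is now clear. The second follows from the Kaplansky density
theorem and dominated convergence. The third follows from the Kaplansky density
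theorem and the bound $Q^N(x)^2\leq\psi(x^*x)\,\varphi(xx^*)$.
\eop

Given $N\subset M$, let $t(\varphi,\psi)$ be the trace of $Q^M$ relative to $Q^N$.
This is the supremum of $\sum_jQ^M(x_j)$ over the finite $Q^N$--orthonormal
families in $N$. Equivalently, it is the squared Hilbert--Schmidt norm of the
contraction that maps $\Delta_N^{1/4}x\xi_\psi$ to $\Delta_M^{1/4}x\xi_\psi$, where
$\Delta_N$ and $\Delta_M$ are the two relative modular operators. We estimate it
by compressing to matrix algebras. Xu \cite{Xu} uses such a compression, for a
single state, to bound the mutual information.

\stat{A.2 Proposition}{Suppose that $N$ is generated by an increasing sequence
of full matrix algebras. Let $\varphi_0,\varphi_1$ be faithful normal states on
$M$. Then
$$
t(\varphi_1,\varphi_0)^2\leq t(\varphi_0,\varphi_0)\;t(\varphi_1,\varphi_1).
$$}

\pf Assume first that $N$ is a full matrix algebra, with matrix units $e_{ab}$.
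Let $M$ act in standard form, with modular conjugation $J$, and write
$\zeta x=Jx^*J\zeta$. Let $\xi_i$ be the vector of $\varphi_i$ in the natural cone.
Since $\Delta_{\varphi_i,\varphi_j}^{1/2}x\xi_j=\xi_ix$, we have
$$
Q^M_{\varphi_i,\varphi_j}(x)=(x\xi_j,\xi_ix).
$$
Let $D_i$ be the density matrix of $\varphi_i$ on $N$. Then
$Q^N_{\varphi_i,\varphi_j}(x)=\Tr(x^*D_i^{1/2}xD_j^{1/2})$, so the elements
$D_i^{-1/4}e_{ab}D_j^{-1/4}$ form an orthonormal basis for this form. With
$\zeta_i=D_i^{-1/4}\xi_iD_i^{-1/4}$ we obtain
$$
t(\varphi_i,\varphi_j)=\sum_{a,b}(e_{ab}\zeta_j,\zeta_ie_{ab})=(\zeta_j,R\zeta_i),
\qquad R\zeta=\sum_{a,b}e_{ba}\zeta e_{ab}.
$$
The operator $R$ is a positive multiple of the Haar average of
$\zeta\mapsto u\zeta u^*$ over the unitary group of $N$. This average is an
orthogonal projection. Hence $R\geq0$, and the Cauchy--Schwarz inequality proves
the statement in this case.

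In general, let $P_k$ be matrix algebras increasing to $N$, and let $t_k$ be
defined by the inclusion $P_k\subset M$. It suffices to show that $t_k\to t$ for
each pair of states. Since $Q^N\leq Q^{P_k}$, we have $t_k\leq t$. For $k\geq m$,
the number $t_k$ is at least the trace of $Q^M$ relative to $Q^{P_k}$ on the
finite--dimensional subspace $P_m$. By Lemma A.1 this converges, as
$k\to\infty$, to the trace of $Q^M$ relative to $Q^N$ on $P_m$. The latter
increases to $t$ as $m\to\infty$, by the density statement of that lemma.
\eop

\end{document}
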